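\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}
\newcommand{\sP}{\mathsf P}\newcommand{\ii}{\mathrm i}\newcommand{\dd}{\mathrm d}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ext}{ext}

\title{Three-point distributions of the Airy sheet\\ and the self-dual Yang--Mills equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The Airy sheet couples the KPZ fixed points started from different initial conditions. The distributions of a single KPZ fixed point are given by Fredholm determinants and are governed by integrable equations. It has been unclear how much of this structure survives the coupling.

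We show that the general three-point distribution of the Airy sheet is integrable. The joint law of the sheet on a $3\times3$ grid is the average, over two circles, of the tau function of an explicit Riemann--Hilbert problem for the exceptional Lie algebra $E_7$. The $36$th power of this tau function is a Fredholm determinant with an elementary kernel. Its dependence on time, positions and heights is governed by the self-dual Yang--Mills equations. The same holds for $2\times5$ grids, with $E_8$ and the power $60$. The proof identifies last passage probabilities with Hilbert series of matrix Schubert varieties, and these with matrix elements in the basic representation of an affine Lie algebra.
\end{abstract}

\section{Introduction}

\subsection{Background}

The directed landscape $\mathcal L(x,s;y,t)$, constructed in \cite{DOV}, is the conjectured scaling limit of planar random metrics in the Kardar--Parisi--Zhang (KPZ) class. Its restriction to one pair of times is the Airy sheet. The KPZ fixed point \cite{MQR} with initial condition $h$ is $\sup_x\{h(x)+\mathcal L(x,0;y,t)\}$, so the sheet describes how all initial conditions evolve under one noise.

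Much is known for a single initial condition. Fredholm determinant formulas at a fixed time were found in \cite{MQR}. Multi-time formulas were obtained for special initial conditions in \cite{JR,Liu}, for compactly supported ones by Liao and Liu \cite{LL}, and on the ring in \cite{BLL}. They are contour integrals of Fredholm determinants. These distributions are also governed by integrable equations: Painlev\'e II at one point \cite{TW94}, differential systems and a Riemann--Hilbert problem for the Airy process \cite{TW03,AvM,BC}, matrix KP for general initial conditions \cite{QR}, and coupled NLS and mKdV systems at several times \cite{BPS}.

Less is known for several initial conditions. The formulas of \cite{MQR} give the probability of $\{\mathcal L(x_i,0;y_j,t)\le a_{ij}\text{ for all }i,j\}$ when $a_{ij}$ has the form $b_i+c_j$. Shift invariance \cite{BGW,Dau} reduces families of mutually crossing pairs to the Airy process. The sheet can be realized as a functional of the Airy line ensemble \cite{DOV,DS}, but this does not produce an equation for its law. Quastel and Remenik \cite[Section 1]{QR} point out that the problem of coupled initial conditions is not known to be integrable.

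Three arbitrary points of the sheet lie in a $3\times3$ grid. In this paper we prove that the joint law on that grid is integrable.

\subsection{Main results}

Throughout, $(k,l)=(3,3)$ or $(2,5)$. Let $\g$ be the complex simple Lie algebra of type $E_7$ in the first case and $E_8$ in the second, and let $\iota=36$ and $\iota=60$, respectively. Fix $t>0$, $x_1>\dots>x_k$ and $y_1<\dots<y_l$, and put
\[
S_{ij}=\mathcal L(x_i,0;y_j,t),\qquad (i,j)\in\sP:=\{1,\dots,k\}\times\{1,\dots,l\}.
\]
By the quadrangle inequality \cite{DOV}, the matrix $S$ almost surely lies in the cone
\[
\mathcal C=\{a\in\R^{\sP}:\ a_{ij}+a_{i+1,j+1}\le a_{i+1,j}+a_{i,j+1}\text{ for all }i<k,\ j<l\}.
\]

\begin{thm}\label{thm:main}
For every $a\in\mathcal C$,
\begin{equation}\label{eq:main}
\PP\Big(\bigcap_{(i,j)\in\sP}\{S_{ij}\le a_{ij}\}\Big)=\oint_{|z_1|=1}\frac{\dd z_1}{2\pi\ii z_1}\oint_{|z_2|=1}\frac{\dd z_2}{2\pi\ii z_2}\ \tau(z_1,z_2).
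\end{equation}
Here $\tau^{\iota}$ is the Fredholm determinant $\mathrm D(1;z_1,z_2)$ of Definition \ref{def:D}. More precisely, $s\mapsto\mathrm D(s;z_1,z_2)$ has an entire $\iota$-th root that equals $1$ at $s=0$, and $\tau(z_1,z_2)$ is the value of this root at $s=1$.
\end{thm}

The restriction to $\mathcal C$ loses no information. Proposition \ref{prop:cone} expresses $\PP(S\le a)$, for every $a\in\R^\sP$, through the right-hand side of \eqref{eq:main}. In particular, Theorem \ref{thm:main} determines every three-point distribution of the Airy sheet.

The parameters enter $\tau$ only through the polynomials
\begin{equation}\label{eq:theta}
\theta_v(\zeta)=\sum_{n=1}^3\theta_{v,n}\zeta^n=\frac t3\zeta^3+(y_j-x_i)\zeta^2-a_{ij}\zeta,\qquad v=(i,j)\in\sP .
\end{equation}
The determinant remains defined when the coefficients $\theta_{v,n}$ vary independently in a real neighborhood of these values. For $\gamma\in\R^\sP$ write $\partial_{n,\gamma}=\sum_v\gamma_v\,\partial/\partial\theta_{v,n}$. In Section \ref{sec:roots} we attach a root $\alpha_v$ of $\g$ to each $v\in\sP$. For $H$ in the real Cartan subalgebra, write $\partial_H=\partial_{1,\gamma}$ with $\gamma_v=(\alpha_v,H)$.

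\begin{thm}\label{thm:pde}
Fix $z_1,z_2$. On the set where $\tau\neq0$, the Riemann--Hilbert problem of Section \ref{sec:rhp} defines a smooth $\g$-valued function $Q$ with the following properties. Let $q_\alpha$ be the coefficient of the root vector $E_\alpha$ in $Q$.
\begin{enumerate}
\item[(a)] For all $H,H'$,
\[
\partial_H\log\tau=-(Q,H),\qquad \partial_H\partial_{H'}\log\tau=\sum_{\alpha>0}(\alpha,H)(\alpha,H')\,q_\alpha q_{-\alpha}.
\]
\item[(b)] For all $\gamma,\gamma'\in\R^\sP$ and $n,n'\in\{1,2\}$, $Q$ solves the self-dual Yang--Mills equation
\begin{equation}\label{eq:sdym}
\partial_{n+1,\gamma}\partial_{n',\gamma'}Q-\partial_{n'+1,\gamma'}\partial_{n,\gamma}Q+[\partial_{n,\gamma}Q,\partial_{n',\gamma'}Q]=0 .
\end{equation}
\item[(c)] $Q$ solves the $N$-wave system $\partial_{H'}[H,Q]-\partial_H[H',Q]=[[H,Q],[H',Q]]$ and, for $n\in\{1,2\}$, the evolution equations
\[
\partial_{n+1,\gamma}[H,Q]=\partial_H\partial_{n,\gamma}Q+[[H,Q],\partial_{n,\gamma}Q].
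\]
\end{enumerate}
\end{thm}

The derivatives in all of the original variables are among the $\partial_{n,\gamma}$. For example, let $\mathsf r_i=\sum_j\partial_{a_{ij}}$, $\mathsf c_j=\sum_i\partial_{a_{ij}}$ and $\mathsf d=\sum_j\partial_{y_j}$. Taking for $\gamma,\gamma'$ the indicators of a row, of a column, or of $\sP$ in \eqref{eq:sdym} gives
\[
\partial_{x_i}\mathsf c_jQ+\partial_{y_j}\mathsf r_iQ+[\mathsf r_iQ,\mathsf c_jQ]=0,\qquad
3\partial_t\mathsf c_jQ+\partial_{y_j}\mathsf dQ+[\mathsf dQ,\mathsf c_jQ]=0 .
\]

\subsection{Outline of the proof and some discussions}

We start from Poisson last passage percolation. By the Gr\"obner basis theorem of Knutson and Miller \cite{KM}, its joint distribution on a grid is a limit of Hilbert series of matrix Schubert varieties. A related connection between Grothendieck polynomials and TASEP is used in \cite{MPPY}. We write the Hilbert series as an integral over $kl$ unitary groups, which for one point is Gessel's formula \cite{Ges}. Applying the Borodin--Okounkov identity \cite{BO} to each group gives a Coulomb gas whose charges have the Gram matrix \eqref{eq:gram}. By the Frenkel--Kac construction \cite{FK}, this gas is a torus average of vacuum expectations of loop group elements. The contours come out in an order that is unsuitable for steepest descent, and we reorder them by an exact identity in the loop group. The scaling limit is then elementary.

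The matrix \eqref{eq:gram} represents, up to sign, the Milnor lattice of $x^{k+1}+y^{l+1}$ \cite{Gab}. For our two grids this is a simple elliptic singularity, and the form is semidefinite with a radical of rank two. The radical accounts for the two integrals in \eqref{eq:main}. It also accounts for \eqref{eq:sdym}: a relation between toroidal Lie algebras and the self-dual Yang--Mills hierarchy is known from \cite{KIT}.

The scope of the result is limited in two ways. For $k,l\ge2$ the form is semidefinite only when $\frac1{k+1}+\frac1{l+1}\ge\frac12$. Up to transposition, such grids are subgrids of the two treated here, and we prove nothing about larger ones. Also, all pairs of points share the same two times. A common generalization of Theorem \ref{thm:main} and the multi-time formula of \cite{LL} is not obtained.

\subsection*{Notation and conventions}
We order $\sP$ by $(i,j)\preceq(i',j')$ if $i\le i'$ and $j\le j'$. Products over $\sP$ are taken row by row, from $(1,1)$ on the left. The invariant form $(\cdot,\cdot)$ on $\g$ gives roots norm $2$ and identifies the Cartan subalgebra $\h$ with its dual. Then $\tr(\ad X\ad X')=\iota\,(X,X')$, since $\iota$ is twice the Coxeter number. Root vectors satisfy $(E_\alpha,E_{-\alpha})=1$. Circles are oriented counterclockwise and vertical lines upward. The letter $w$ is used before the scaling limit and $\zeta$ after it.

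\subsection*{Organization of the paper}
Section \ref{sec:formula} defines the determinant and the Riemann--Hilbert problem. Section \ref{sec:poisson} proves the formula for Poisson last passage percolation, and Section \ref{sec:limit} takes its limit. Section \ref{sec:cone} passes from $\mathcal C$ to arbitrary thresholds. Theorem \ref{thm:pde} is proved in Section \ref{sec:pde}.

\section{Multipoint distribution formula for the Airy sheet}\label{sec:formula}

\subsection{The roots}\label{sec:roots}

We choose roots $\alpha_v$, $v\in\sP$, with
\begin{equation}\label{eq:gram}
(\alpha_v,\alpha_{v'})=\1_{v\preceq v'}+\1_{v'\preceq v}.
\end{equation}
For the $3\times3$ grid, let $\epsilon_1,\dots,\epsilon_8$ be the standard basis of $\R^8$ and take
\[
(\alpha_{ij})=\begin{pmatrix}
\epsilon_1+\epsilon_5&\epsilon_1+\epsilon_2&\frac12(1,1,-1,1,1,1,1,-1)\\
\epsilon_1-\epsilon_2&\epsilon_1+\epsilon_3&\epsilon_1+\epsilon_4\\
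\frac12(1,-1,-1,-1,1,1,-1,1)&\epsilon_1-\epsilon_4&\epsilon_1+\epsilon_6
\end{pmatrix}.
\]
These are roots of $E_8$ orthogonal to $\epsilon_7+\epsilon_8$, hence roots of $E_7$.

For the $2\times5$ grid, use the model of $E_8$ in $\R^{\{0,\dots,8\}}/\R(1,\dots,1)$. Its roots are the $\epsilon_i-\epsilon_j$ and the $\epsilon_I=\sum_{i\in I}\epsilon_i$ with $|I|\in\{3,6\}$, and $(\epsilon_I,\epsilon_J)=|I\cap J|-|I||J|/9$. Take
\[
\alpha_{1j}=\epsilon_0-\epsilon_j,\qquad(\alpha_{21},\dots,\alpha_{25})=(\epsilon_{023456},\ \epsilon_{034567},\ \epsilon_{045},\ \epsilon_{056},\ \epsilon_0-\epsilon_8).
\]

In both cases one checks directly that \eqref{eq:gram} holds and that
\begin{equation}\label{eq:indep}
\text{the roots }\alpha_v\text{ with }v\ne(1,1),(1,2)\text{ are linearly independent.}
\end{equation}

\subsection{Fredholm determinant representation}\label{sec:det}

Let $f_v$, $v\in\sP$, be nonvanishing holomorphic functions. In the limit formula $f_v=e^{\theta_v}$. Put $z_{(1,1)}=z_1$, $z_{(1,2)}=z_2$, and $z_v=1$ for all other $v$. Define the $\g$-valued functions
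\[
e_v=z_vf_vE_{\alpha_v},\qquad \bar e_v=z_v^{-1}f_v^{-1}E_{-\alpha_v},
\]
and, for $s\in\C$,
\begin{gather*}
A_i=s\sum_{j}e_{ij},\qquad B_i=s\sum_j\bar e_{ij},\qquad \Lambda_{ij}=\sum_{j'<j}s^{j-j'}[e_{ij},\bar e_{ij'}],\\
\tilde A=A_3+s^2[[e_{22},\bar e_{21}],e_{31}]+s^2[[e_{23},\bar e_{22}],e_{32}]+s^3[[e_{23},\bar e_{21}],e_{31}]\qquad(k=3).
\end{gather*}
Let $\boldsymbol\Lambda_i$ stand for the list $\Lambda_{i2},\dots,\Lambda_{il}$. We define a sequence $(T_1,\dots,T_p)$ by
\begin{equation}\label{eq:word}
\begin{aligned}
k=2:\quad&\big(A_1,\ \boldsymbol\Lambda_1,\ A_2;\quad[A_2,B_1];\quad-B_1,\ \boldsymbol\Lambda_2,\ -B_2\big),\\
k=3:\quad&\big(A_1,\ \boldsymbol\Lambda_1,\ A_2,\ [A_2,B_1],\ \tilde A;\quad[\tilde A,B_1];\quad-B_1,\ \boldsymbol\Lambda_2,\ [A_3,B_2],\ -B_2,\ \boldsymbol\Lambda_3,\ -B_3\big).
\end{aligned}
\end{equation}
The semicolons divide it into a first, a middle and a last part.

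Each $T_b$ is a sum of terms $c\,f^mE_\beta$, where $m\in\Z^\sP$, $f^m=\prod_vf_v^{m_v}$, $\beta=\sum_vm_v\alpha_v$, and $c$ is a monomial in $s,z_1^{\pm1},z_2^{\pm1}$ that vanishes at $s=0$. Write $|m|=\sum_vm_v$ and $\kappa(m)=\sum_{i,j}m_{ij}(y_j-x_i)$.

\begin{lm}\label{lm:weights}
\begin{enumerate}
\item[(a)] For each $b$ there is $\varphi_b$ that pairs positively with every root occurring in $T_b$.
\item[(b)] Every term of the first part has $|m|\in\{0,1\}$, every term of the middle part has $|m|=0$, and every term of the last part has $|m|\in\{0,-1\}$. Every term with $|m|=0$ has $\kappa(m)>0$.
\end{enumerate}
\end{lm}

\begin{proof}
The roots of $\tilde A$ have the form $\beta_{jj'}=\alpha_{3j}+\alpha_{2j'}-\alpha_{2j}$ with $j\le j'$, and
\begin{equation}\label{eq:beta}
(\beta_{jj'},\alpha_{1i})=\1_{i\le j'}.
\end{equation}
Put $\varrho_i=\sum_j\alpha_{ij}$. For $A_i$, $-B_i$, $\Lambda_{ij}$ and $\tilde A$, take $\varphi=\alpha_{i1}$, $-\alpha_{i1}$, $\alpha_{ij}$ and $\alpha_{11}$, respectively. For $[A_{i+1},B_i]$ take $\varrho_{i+1}-\varrho_i$, which pairs to $l+1-j$ with $\alpha_{i+1,j}$ and to $j$ with $-\alpha_{ij}$. For $[\tilde A,B_1]$ take $\varrho_3-\varrho_1-\alpha_{11}$, which pairs to $4+j-2j'+i+\1_{i=1}\ge1$ with $\beta_{jj'}-\alpha_{1i}$. This proves (a).

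The statement about $|m|$ is clear from \eqref{eq:word}. For distinct roots $\alpha,\alpha'$, the bracket $[E_\alpha,E_{-\alpha'}]$ vanishes unless $(\alpha,\alpha')=1$. By \eqref{eq:gram} and \eqref{eq:beta}, each $m$ with $|m|=0$ is therefore a sum of one or two differences $\1_{v'}-\1_v$ with $v\preceq v'$, at least one of them nonzero. Since $y_j-x_i$ is strictly increasing on $\sP$, we get $\kappa(m)>0$.
\end{proof}

Fix a basis of $\g$ consisting of the root vectors and a basis of $\h$, and let $d=\dim\g$. For each $b$, order the basis by decreasing pairing of the weights with $\varphi_b$. Then $\mathsf N=e^{\ad T_b}-I$ is strictly upper triangular, so
\begin{equation}\label{eq:columns}
e^{\ad T_b}=(I+\mathsf N\pi_d)\cdots(I+\mathsf N\pi_2)(I+\mathsf N\pi_1),
\end{equation}
where $\pi_n$ is the projection on the $n$-th basis vector. Doing this for $b=1,\dots,p$ gives
\[
e^{\ad T_1}\cdots e^{\ad T_p}=J_1J_2\cdots J_{pd},\qquad J_\ell=I+\mathbf p_\ell\mathbf c_\ell .
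\]
Here $\mathbf p_\ell$ is a column of some $e^{\ad T_b}-I$, $\mathbf c_\ell$ is the corresponding constant coordinate row vector, and $\mathbf c_\ell\mathbf p_\ell=0$.

Choose lines $\Gamma_\ell=c_\ell+\ii\R$ with $c_1>\dots>c_{pd}$. We require $tc_\ell>\max|\kappa(m)|$ for the factors that come from the first part, and $tc_\ell<-\max|\kappa(m)|$ for those from the last part. By Lemma \ref{lm:weights}(b),
\begin{equation}\label{eq:decay}
t|m|c_\ell+\kappa(m)>0
\end{equation}
for every term of $T_b$ and every line belonging to $T_b$. With $f_v=e^{\theta_v}$, the function $|f^m(c+\ii u)|$ is a constant multiple of $e^{-(t|m|c+\kappa(m))u^2}$. Hence $\mathbf p_\ell$ has Gaussian decay on $\Gamma_\ell$.

\begin{defn}\label{def:D}
Let $f_v=e^{\theta_v}$. On $\bigcup_\ell\Gamma_\ell$ with the measure $\dd\zeta/2\pi\ii$, define the scalar kernel
\[
\mathrm K(\zeta,\zeta')=\frac{\mathbf c_{\ell'}\,\mathbf p_\ell(\zeta)}{\zeta'-\zeta}\quad\text{for }\zeta\in\Gamma_\ell,\ \zeta'\in\Gamma_{\ell'},\ \ell\ne\ell',
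\]
and $\mathrm K(\zeta,\zeta')=0$ if $\ell=\ell'$. We set $\mathrm D(s;z_1,z_2)=\det(\mathrm I-\mathrm K)$, defined by its Fredholm series.
\end{defn}

By Hadamard's inequality the series converges locally uniformly in the parameters, and $\mathrm D$ is entire in $s$.

\subsection{The Riemann--Hilbert problem}\label{sec:rhp}

We look for a matrix function $\Phi$, analytic off the lines, with
\begin{equation}\label{eq:rhp}
\Phi_\ell=\Phi_{\ell-1}J_\ell\ \text{ on }\Gamma_\ell,\qquad\Phi(\zeta)\to I\ \text{ as }\zeta\to\infty .
\end{equation}
Here $\Phi_{\ell-1}$ and $\Phi_\ell$ are the branches to the right and to the left of $\Gamma_\ell$. They continue analytically by \eqref{eq:rhp}. When $s=1$, we show in Section \ref{sec:pde} that
\[
\Phi(\zeta)=I+\zeta^{-1}\ad Q+O(\zeta^{-2})
\]
for a unique $Q\in\g$. This is the function $Q$ of Theorem \ref{thm:pde}.

The definitions above also make sense on nested circles, with $\Gamma_1$ outermost, when the $f_v$ are holomorphic on $\C^*$. The next lemma covers both settings. It belongs to the theory of integrable operators \cite{IIKS,Ber}, and we include the proof to fix the signs.

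\begin{lm}\label{lm:var}
If $\mathrm D\neq0$, then \eqref{eq:rhp} has a unique solution, and for any derivative $\delta$ in the parameters,
\begin{equation}\label{eq:var}
\delta\log\mathrm D=\sum_\ell\int_{\Gamma_\ell}\tr\big(\Phi_{\ell-1}^{-1}\Phi_{\ell-1}'\,\delta J_\ell\,J_\ell^{-1}\big)\frac{\dd\zeta}{2\pi\ii}.
\end{equation}
\end{lm}

\begin{proof}
Let $\phi=(\mathrm I-\mathrm K)^{-1}\mathbf p$ and $\Phi(\zeta)=I+\int\frac{\phi(\zeta')\mathbf c(\zeta')}{\zeta'-\zeta}\frac{\dd\zeta'}{2\pi\ii}$. Since $\mathbf c_\ell\mathbf p_\ell=0$, we have $\Phi\mathbf p=\phi$ on the contours, and \eqref{eq:rhp} follows. As $\det J_\ell=1$, Liouville's theorem gives $\det\Phi=1$ and uniqueness.

Put $\psi=\mathbf c\,\Phi^{-1}$ and $\mathrm R(\zeta,\zeta')=\psi(\zeta')\phi(\zeta)/(\zeta'-\zeta)$. Partial fractions give $\mathrm K\mathrm R=\mathrm R-\mathrm K$, so $\mathrm R$ is the resolvent kernel. The kernel $\delta\mathrm K$ vanishes on the diagonal. Therefore
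\[
\delta\log\mathrm D=-\iint\delta\mathrm K(\zeta,\zeta')\mathrm R(\zeta',\zeta)\frac{\dd\zeta'}{2\pi\ii}\frac{\dd\zeta}{2\pi\ii}=\int\psi(\zeta)\Phi'(\zeta)\,\delta\mathbf p(\zeta)\frac{\dd\zeta}{2\pi\ii}.
\]
This is \eqref{eq:var}, because $\delta J_\ell J_\ell^{-1}=\delta\mathbf p_\ell\,\mathbf c_\ell$.
\end{proof}

\section{Multipoint distribution formulas for Poisson last passage percolation}\label{sec:poisson}

Let $X_1>\dots>X_k>X_{k+1}=0$ and $0=Y_0<Y_1<\dots<Y_l$. For a Poisson process of intensity one in the plane, let $G_{ij}$ be the length of a longest increasing chain in $[-X_i,0]\times[0,Y_j]$. Given integers $r_{ij}$, put $r_{k+1,j}=r_{i0}=0$ and call $r$ \emph{admissible} if
\begin{equation}\label{eq:adm}
n_{ij}:=r_{ij}-r_{i+1,j}-r_{i,j-1}+r_{i+1,j-1}\ge0\qquad\text{for all }(i,j)\in\sP.
\end{equation}
In this section
\begin{equation}\label{eq:f}
f_v(w)=w^{-r_v}\exp\big(Y_j(w-1)-X_i(w^{-1}-1)\big),\qquad v=(i,j),
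\end{equation}
and $\mathcal D(s;z_1,z_2)$ denotes the determinant of Definition \ref{def:D} formed with these functions on nested circles.

\begin{thm}\label{thm:poisson}
For any integers $r_v$ there is a function $\mathcal T(s;z_1,z_2)$, holomorphic on $\C\times(\C^*)^2$, with $\mathcal T(0;\cdot)=1$ and $\mathcal T^\iota=\mathcal D$. If $r$ is admissible, then
\[
\PP(G\le r)=\oint\frac{\dd z_1}{2\pi\ii z_1}\oint\frac{\dd z_2}{2\pi\ii z_2}\,\mathcal T(1;z_1,z_2).
\]
\end{thm}

The proof occupies the rest of this section.

\subsection{An integral over unitary groups}

Let $\mu$ be the M\"obius matrix of $\sP$ and $\nu=\mu^{-1}=(\1_{v\preceq v'})$. Thus $\mu_{vv'}$ equals $1$ if $v'-v\in\{(0,0),(1,1)\}$, equals $-1$ if $v'-v\in\{(1,0),(0,1)\}$, and vanishes otherwise. By \eqref{eq:gram}, the matrix $\mu+\mu^{\mathsf T}=\mu(\nu+\nu^{\mathsf T})\mu^{\mathsf T}$ is positive semidefinite.

\begin{prop}\label{prop:unitary}
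Let $r$ be admissible and let $R_v>0$ be strictly decreasing on $\sP$. Let $U_v$ be independent, with $U_v/R_v$ Haar distributed on the unitary group $U(r_v)$. Then
\begin{equation}\label{eq:unitary}
\PP(G\le r)=e^{-X_1Y_l}\,\mathbb E\Big[e^{\sum_j(Y_j-Y_{j-1})\tr U_{1j}+\sum_i(X_i-X_{i+1})\tr U_{il}^{-1}}\prod_{v\prec v'}\det(I-U_v^{-1}\otimes U_{v'})^{\mu_{vv'}}\Big].
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: a Hilbert series.} Let $M$ be a matrix of variables. Its column blocks $\mathsf I_1,\dots,\mathsf I_l$, from left to right, have sizes $\lfloor(Y_j-Y_{j-1})/\varepsilon\rfloor$. Its row blocks $\mathsf O_k,\dots,\mathsf O_1$, from top to bottom, have sizes $\lfloor(X_i-X_{i+1})/\varepsilon\rfloor$. Let $M^{ij}$ be the north-west submatrix formed by the blocks $\mathsf O_{i'}$ with $i'\ge i$ and $\mathsf I_{j'}$ with $j'\le j$. Let $\mathcal I$ be the ideal generated by the $(r_{ij}+1)$-minors of all the $M^{ij}$.

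For small $\varepsilon$, consider the partial permutation with $n_{ij}$ ones in block $(i,j)$, increasing along each row block and each column block, with empty rows and columns placed last in their blocks. Its essential set consists of block corners, so $\mathcal I$ is its Schubert determinantal ideal \cite{Ful}. Such an ideal is prime \cite{Ful}, and its defining minors form a Gr\"obner basis for antidiagonal term orders \cite[Theorems A and B]{KM}.

Hence $\C[M]/\mathcal I$ has a basis indexed by the nonnegative integer matrices whose support contains no antidiagonal chain of length $r_{ij}+1$ inside any $M^{ij}$. Give each variable the weight $\varepsilon^2$. The Hilbert series, multiplied by $(1-\varepsilon^2)^{\#\text{entries}}$, is the probability of this event for i.i.d.\ geometric entries. As $\varepsilon\to0$ the support tends to the Poisson process, so this probability tends to $\PP(G\le r)$.

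\emph{Step 2: a ring of invariants.} Put $\mathsf V_v=\C^{r_v}$. Consider linear maps
\[
\mathsf I_j\to\mathsf V_{1j},\qquad\mathsf V_{ij}\to\mathsf V_{i,j+1},\qquad\mathsf V_{ij}\to\mathsf V_{i+1,j},\qquad\mathsf V_{il}\to\mathsf O_i .
\]
Let $\mathcal Z$ be the affine scheme on which all squares commute. The invariants of $\prod_vGL(\mathsf V_v)$ in $\C[\mathcal Z]$ are generated by the entries of the compositions $\mathsf I_j\to\mathsf O_i$ \cite{Lus}. These compositions form a matrix $M$. Since $M^{ij}$ factors through $\mathsf V_{ij}$, the ring of invariants is a quotient of $\C[M]/\mathcal I$.

Conversely, every numerical matrix with $\operatorname{rank}M^{ij}\le r_{ij}$ comes from a point of $\mathcal Z$: take for $\mathsf V_{ij}$ the image of $M^{ij}$, padded by a summand on which all maps vanish. As $\mathcal I$ is radical, the ring of invariants equals $\C[M]/\mathcal I$.

\emph{Step 3: $\mathcal Z$ is a complete intersection.} Regard the column $\mathsf V_{1j}\to\dots\to\mathsf V_{kj}$ as a representation $N_j$ of the linear quiver with $k$ vertices. The horizontal maps are homomorphisms $N_j\to N_{j+1}$. Write $\ext=\dim\operatorname{Ext}^1$. The orbit of $N_j$ has codimension $\ext(N_j,N_j)$, and $\dim\operatorname{Hom}(N_j,N_{j+1})$ exceeds its expected value by $\ext(N_j,N_{j+1})$. There are finitely many orbits, so it suffices to prove
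\begin{equation}\label{eq:ext}
\sum_{j<l}\ext(N_j,N_{j+1})\le\sum_{j\le l}\ext(N_j,N_j).
\end{equation}

The indecomposable representations are intervals, and $\ext([a,b],[a',b'])=\1_{a<a'\le b+1\le b'}$. Let $c^j_{ab}$ be the multiplicity of $[a,b]$ in $N_j$, for $a\ge2$. Then
\[
\ext(N_j,N_{j'})=\sum_{a',b'}c^{j'}_{a'b'}\dim\ker(\mathsf V_{a'-1,j}\to\mathsf V_{b'j})=\sum_{a',b'}c^{j'}_{a'b'}(r_{a'-1,j}-r_{b'j})+\chi(c^j,c^{j'}),
\]
where $\chi(c,c')=\sum_{2\le a'\le a\le b'\le b}c_{ab}c'_{a'b'}$ counts the cokernels. By \eqref{eq:adm}, $r_{a'-1,j}-r_{b'j}$ is nonnegative and nondecreasing in $j$. So \eqref{eq:ext} follows once we know
\[
\sum_{j\le l}\chi(c^j,c^j)-\sum_{j<l}\chi(c^j,c^{j+1})\ge0 .
\]
For $k=2$ we have $\chi(c,c')=c_{22}c'_{22}$, and this is clear. For $k=3$ the left side equals $\tilde c^{\,\mathsf T}\mu\,\tilde c$ with $(\tilde c_{1j},\tilde c_{2j},\tilde c_{3j})=(c^j_{33},-c^j_{23},c^j_{22})$, which is nonnegative.

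\emph{Step 4.} By Step 3 the Koszul complex of the commutation relations is exact. Give the weight $\varepsilon$ to the maps out of the $\mathsf I_j$ and into the $\mathsf O_i$. The Molien--Weyl formula then expresses the Hilbert series of the invariants as
\[
\mathbb E\Big[\prod_j\det(I-\varepsilon U_{1j})^{-\dim\mathsf I_j}\prod_i\det(I-\varepsilon U_{il}^{-1})^{-\dim\mathsf O_i}\prod_{v\prec v'}\det(I-U_v^{-1}\otimes U_{v'})^{\mu_{vv'}}\Big].
\]
The radii $R_v$ make all the geometric series converge and do not affect the invariant part. Letting $\varepsilon\to0$ gives \eqref{eq:unitary}.
\end{proof}

\subsection{Series expansion and vertex operators}

Let $\mathrm C(\mathbf w;\tilde{\mathbf w})=\det[(w_a-\tilde w_b)^{-1}]$. Let $\xi_1,\xi_2,\dots$ be independent centered complex Gaussians with $\mathbb E|\xi_n|^2=n$. The Borodin--Okounkov identity \cite{BO}, with its kernel written as a double contour integral, says the following. For a polynomial $F$ in the variables $\tr U^{n}$ and $\tr U^{-n}$, $n\ge1$,
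\begin{equation}\label{eq:BO}
\int_{U(r)}F\,\dd U=\sum_{m\ge0}\frac{(-1)^m}{m!^2}\oint\!\cdots\!\oint\mathrm C(\mathbf w;\tilde{\mathbf w})^2\ \mathbb EF(\xi+\sigma,\bar\xi+\sigma')\prod_{a=1}^m\Big(\frac{\tilde w_a}{w_a}\Big)^{r}\frac{\dd w_a}{2\pi\ii}\frac{\dd\tilde w_a}{2\pi\ii}.
\end{equation}
Here $|w_a|>|\tilde w_b|$, $\sigma_n=\sum_a(\tilde w_a^n-w_a^n)$ and $\sigma'_n=\sum_a(w_a^{-n}-\tilde w_a^{-n})$. The usual statement is the generating function of \eqref{eq:BO}, in which $F$ is the exponential of a linear form.

\begin{lm}\label{lm:series}
For admissible $r$,
\begin{equation}\label{eq:series}
\begin{aligned}
\PP(G\le r)=\sum_{m\in\Z_{\ge0}^\sP}\prod_v\frac{(-1)^{m_v}}{m_v!^2}\oint\!\cdots\!\oint\ &\prod_{v\prec v'}\prod_{a,b}\frac{(w^v_a-w^{v'}_b)(\tilde w^v_a-\tilde w^{v'}_b)}{(w^v_a-\tilde w^{v'}_b)(\tilde w^v_a-w^{v'}_b)}\\
&\times\prod_v\mathrm C(\mathbf w^v;\tilde{\mathbf w}^v)^2\prod_{a=1}^{m_v}\frac{f_v(w^v_a)}{f_v(\tilde w^v_a)}\frac{\dd w^v_a}{2\pi\ii}\frac{\dd\tilde w^v_a}{2\pi\ii},
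\end{aligned}
\end{equation}
where the circles satisfy $|w^v|>|\tilde w^v|>|w^{v'}|$ whenever $v$ comes before $v'$.
\end{lm}

\begin{proof}
Let $p_n=(\tr U_v^n)_v$ and $p'_n=(\tr U_v^{-n})_v$. The integrand of \eqref{eq:unitary} is
\[
\exp\Big(\mathbf a^{\mathsf T}p_1+p_1'^{\mathsf T}\mathbf b-\sum_{n\ge1}\tfrac1n\,p_n'^{\mathsf T}(\mu-I)p_n\Big),
\]
where $\mathbf a$ has the entries $Y_j-Y_{j-1}$ on the first row of $\sP$ and $\mathbf b$ has the entries $X_i-X_{i+1}$ on the last column. Expand it in monomials and apply \eqref{eq:BO} to each $U_v$, with $|w^v|=5R_v$ and $|\tilde w^v|=R_v/5$. Since $\det\mu=1$, the Gaussian expectation is
\[
\exp\Big(\mathbf a^{\mathsf T}\nu\,\mathbf b+\mathbf a^{\mathsf T}\nu\,\sigma_1+\sigma_1'^{\mathsf T}\nu\,\mathbf b+\sum_{n\ge1}\tfrac1n\,\sigma_n'^{\mathsf T}(\nu-I)\sigma_n\Big).
\]
We have $\mathbf a^{\mathsf T}\nu\,\mathbf b=X_1Y_l$, $(\mathbf a^{\mathsf T}\nu)_{ij}=Y_j$ and $(\nu\,\mathbf b)_{ij}=X_i$. The sum over $n$ produces the cross-ratios in \eqref{eq:series}. Changing the sign of all variables gives the functions \eqref{eq:f}.

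It remains to justify the interchanges. Wick's formula has nonnegative coefficients. So the sum of the absolute values of all terms of the Gaussian expectation is bounded by the same expression, with absolute values inserted and with $\nu$ replaced by $(I-|\mu-I|)^{-1}$. For any $\eta>0$ this is at most $\exp(\eta|m|^2+C|m|+C)$ once the radii $R_v$ are sufficiently separated. On the other hand, Cauchy's product formula gives $|\mathrm C(\mathbf w^v;\tilde{\mathbf w}^v)|\le R_v^{-m_v}2^{-m_v^2}$. Hence everything converges absolutely.
\end{proof}

Let $\hat\g=\g\otimes\mathcal O(\C^*)\oplus\C\mathsf c$ be the affine Lie algebra, with cocycle $\oint(\partial_wX,X')\frac{\dd w}{2\pi\ii}$. Let $\langle\cdot\rangle$ be the vacuum expectation in its basic representation. Thus $\mathsf c$ acts by $1$, entire loops annihilate the vacuum, and loops holomorphic off $0$ that vanish at infinity annihilate the covacuum. The Frenkel--Kac construction \cite{FK} gives
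\begin{equation}\label{eq:FK}
\big\langle(g_1E_{\beta_1})\cdots(g_nE_{\beta_n})\big\rangle=\pm\oint\!\cdots\!\oint_{|w_1|>\dots>|w_n|}\prod_{a<b}(w_a-w_b)^{(\beta_a,\beta_b)}\prod_ag_a(w_a)\frac{\dd w_a}{2\pi\ii}
\end{equation}
if $\sum_a\beta_a=0$, and zero otherwise. The resulting rational correlation function is symmetric under permutations of the fields. Its sign is $+$ when the roots can be grouped in opposite pairs.

\begin{lm}\label{lm:entire}
For any roots $\beta_a$ and any $g_a\in\mathcal O(\C^*)$, the power series $\langle e^{s_1g_1E_{\beta_1}}\cdots e^{s_ng_nE_{\beta_n}}\rangle$ is entire in $s_1,\dots,s_n$.
\end{lm}

\begin{proof}
Consider the coefficient of $\prod_as_a^{m_a}$, of total degree $|m|$. In \eqref{eq:FK}, place the $m_a$ variables of the $a$-th factor on the circle of radius $R^{-a}$, with $R\ge2$. Replacing each difference by the larger radius costs at most a factor $4$ for each pair. With $\Sigma_a=\sum_{b\le a}m_b\beta_b$, summation by parts bounds the integral by
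\[
C_R^{|m|}\,2^{|m|^2}R^{-\frac12\sum_a\|\Sigma_a\|^2}.
\]
Since $\|\Sigma_a-\Sigma_{a-1}\|^2=2m_a^2$, we have $\sum_a\|\Sigma_a\|^2\ge|m|^2/(2n)$. Now take $R$ large.
\end{proof}

Expand $\langle\prod_ve^{e_v}e^{-\bar e_v}\rangle$ by \eqref{eq:FK}. By \eqref{eq:indep}, the constant term in $z_1,z_2$ retains exactly the terms in which $e_v$ and $\bar e_v$ occur equally often for every $v$. By \eqref{eq:gram}, these are the terms of \eqref{eq:series}. Therefore
\begin{equation}\label{eq:vev}
\PP(G\le r)=\oint\frac{\dd z_1}{2\pi\ii z_1}\oint\frac{\dd z_2}{2\pi\ii z_2}\ \Big\langle\prod_{v}e^{e_v}e^{-\bar e_v}\Big\rangle .
\end{equation}

\subsection{Reordering the contours}

All brackets in this subsection are taken in $\hat\g$. A central term can arise only in total weight zero. We use the following observation.

\begin{itemize}
\item[(H)] Let $A$ be a sum of loops $gE_\alpha$ whose roots satisfy $(\alpha,\alpha')\ge1$. Let $B$ be a sum of loops $gE_{-\beta}$ with $(\alpha,\beta)\le1$ for all roots involved. Then $[A,[A,B]]=0$, because $\|\alpha+\alpha'-\beta\|^2\ge4$.
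\end{itemize}
The same holds with all signs reversed. If $[A,B]$ commutes with both $A$ and $B$, then
\begin{equation}\label{eq:heis}
e^{-B}e^A=e^Ae^{[A,B]}e^{-B}.
\end{equation}

Put $C_i=e^{\Lambda_{i2}}\cdots e^{\Lambda_{il}}$ and
\[
\mathcal T(s;z_1,z_2)=\Big\langle\prod_{i=1}^ke^{A_i}\,C_i\,e^{-B_i}\Big\rangle .
\]
The summands of each of $A_i$, $B_i$ and $\Lambda_{ij}$ commute. By Lemma \ref{lm:entire}, $\mathcal T$ is holomorphic on $\C\times(\C^*)^2$. Also $\mathcal T(0;\cdot)=1$.

\begin{lm}\label{lm:reorder}
\begin{enumerate}
\item[(a)] $\mathcal T(1;z_1,z_2)=\langle\prod_ve^{e_v}e^{-\bar e_v}\rangle$.
\item[(b)] As formal power series in $s$, $\ \prod_ie^{A_i}C_ie^{-B_i}=e^{T_1}\cdots e^{T_p}$.
\end{enumerate}
\end{lm}

\begin{proof}
(a) Fix a row and drop its index. Let $\sigma$ be a formal variable. We claim that
\[
\prod_{j\le n}e^{\sigma e_j}e^{-\sigma\bar e_j}=e^{\sigma\sum_{j\le n}e_j}\ \prod_{j=2}^n e^{\sigma^2\sum_{j'<j}[e_j,\bar e_{j'}]}\ e^{-\sigma\sum_{j\le n}\bar e_j}.
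\]
To pass from $n$ to $n+1$, move $e^{\sigma e_{n+1}}$ across the last factor by (H) and \eqref{eq:heis}. It commutes with the remaining factors, since $(\alpha_{n+1},\alpha_j-\alpha_{j'})=0$ and $(\alpha_{n+1},\alpha_j)=1$. Multiply these identities over the rows and take expectations. Both sides are entire in $\sigma$ by Lemma \ref{lm:entire}, so we may set $\sigma=1$.

(b) By (H), the identity \eqref{eq:heis} applies to $e^{-B_i}e^{A_{i+1}}$. This settles $k=2$. For $k=3$ it leaves the product $e^{-B_1}C_2e^{A_3}$, and we must show that
\begin{equation}\label{eq:cross}
e^{-B_1}C_2\,e^{A_3}=e^{\tilde A}e^{[\tilde A,B_1]}e^{-B_1}C_2 .
\end{equation}
Write $\lambda_{jj'}=[e_{2j},\bar e_{2j'}]$, so that $C_2=e^{s\lambda_{21}}e^{s^2\lambda_{31}+s\lambda_{32}}$. Since $[[e_{23},\bar e_{22}],e_{22}]=e_{23}$ and $[\lambda_{32},\bar e_{21}]=0$, we have $[\lambda_{32},\lambda_{21}]=\lambda_{31}$. Using \eqref{eq:gram} to decide which brackets vanish, we find
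\begin{align*}
\Ad(C_2)e_{31}&=e_{31}+s[\lambda_{21},e_{31}]+s^2[\lambda_{31},e_{31}],&\Ad(C_2^{-1})\bar e_{11}&=\bar e_{11},\\
\Ad(C_2)e_{32}&=e_{32}+s[\lambda_{32},e_{32}],&\Ad(C_2^{-1})\bar e_{12}&=\bar e_{12}-s[\lambda_{21},\bar e_{12}],\\
\Ad(C_2)e_{33}&=e_{33},&\Ad(C_2^{-1})\bar e_{13}&=\bar e_{13}-s^2[\lambda_{31},\bar e_{13}]-s[\lambda_{32},\bar e_{13}].
\end{align*}
In the second line the terms of order $s^2$ have cancelled. Indeed, $[\lambda_{21},e_{32}]=[\lambda_{32},\bar e_{12}]=0$, and hence
\[
[\lambda_{31},e_{32}]+[\lambda_{21},[\lambda_{32},e_{32}]]=0,\qquad-[\lambda_{31},\bar e_{12}]+[\lambda_{32},[\lambda_{21},\bar e_{12}]]=0 .
\]
This cancellation is essential: the lost terms have the roots $\alpha_{12}$ and $-\alpha_{32}$, which would violate the hypothesis of (H).

The left column shows that $\Ad(C_2)A_3=\tilde A$. By \eqref{eq:beta} and (H), $[B_1,[B_1,\tilde A]]=0$. The right column shows that the roots of $\tilde B=\Ad(C_2^{-1})B_1$ have the form $-(\alpha_{1j'}+\alpha_{2j}-\alpha_{2j'})$ with $j\le j'$. Moreover,
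\[
(\alpha_{1j'}+\alpha_{2j}-\alpha_{2j'},\alpha_{3i})=\1_{j\le i}.
\]
So (H) gives $[A_3,[A_3,\tilde B]]=0$. Applying $\Ad(C_2)$, we get $[\tilde A,[\tilde A,B_1]]=0$. Now \eqref{eq:cross} follows from $C_2e^{A_3}=e^{\tilde A}C_2$ and \eqref{eq:heis}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:poisson}}

By \eqref{eq:vev} and Lemma \ref{lm:reorder}(a), it remains to prove $\mathcal T^\iota=\mathcal D$. Both sides are entire in $s$ and equal $1$ at $s=0$. It is therefore enough to compare their logarithmic derivatives as formal series in $s$.

The algebra $\hat\g$ is the direct sum of the loops holomorphic off $0$ that vanish at infinity, the center, and the entire loops. Order by order in $s$, we can thus factor
\[
e^{T_1}\cdots e^{T_p}=e^{Z_-}\,e^{\omega\mathsf c}\,e^{Z_+},
\]
and $\mathcal T=e^\omega$ by Lemma \ref{lm:reorder}(b). Put
\[
\hat\Psi_b=e^{-Z_-}e^{T_1}\cdots e^{T_b},\qquad\Psi_b=e^{-\ad Z_-}e^{\ad T_1}\cdots e^{\ad T_b},
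\]
where $\Psi_b$ is a matrix function of $w$. Then $\Psi_0$ is holomorphic off $0$ and tends to $I$ at infinity, while $\Psi_p$ is entire. By uniqueness, $\Psi_b$ is the Taylor series in $s$ of the branch $\Phi_{bd}$ of the solution of \eqref{eq:rhp} on circles.

Write $\partial_se^{T_b}=Z_be^{T_b}$. By Lemma \ref{lm:weights}(a), $T_b$ takes values in a nilpotent subalgebra on which the invariant form vanishes. Hence $Z_b$ is a loop without central term. Since $e^{\pm Z_-}$ fixes the covacuum and $e^{Z_+}$ fixes the vacuum,
\[
\partial_s\log\mathcal T=\sum_b\big\langle\hat\Psi_{b-1}Z_b\hat\Psi_{b-1}^{-1}\big\rangle=\frac1\iota\sum_b\oint\tr\big(\Psi_{b-1}^{-1}\Psi_{b-1}'\,\ad Z_b\big)\frac{\dd w}{2\pi\ii}.
\]
The second equality holds because a loop has zero expectation, so only the central term of the adjoint action \cite[Section 4.3]{PS} contributes.

Now apply \eqref{eq:var} with $\delta=\partial_s$, and deform the $d$ circles belonging to $T_b$ to one circle. Let $\Pi_\ell$ be the product of the factors in \eqref{eq:columns} that stand to the left of $J_\ell$, so that $\Phi_{\ell-1}=\Psi_{b-1}\Pi_\ell$. The matrices $\Pi_\ell^{-1}\Pi_\ell'$ and $\delta J_\ell J_\ell^{-1}$ are strictly upper triangular, so their product is traceless. Also
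\[
\sum_\ell\Pi_\ell\,\delta J_\ell J_\ell^{-1}\,\Pi_\ell^{-1}=\ad Z_b .
\]
Hence $\partial_s\log\mathcal D=\iota\,\partial_s\log\mathcal T$. \qed

\section{Convergence of the Poisson formula}\label{sec:limit}

For $a\in\R^\sP$ and large $N$, set
\[
X_i=tN+2x_iN^{2/3},\qquad Y_j=tN+2y_jN^{2/3},\qquad r_{ij}=\lfloor X_i+Y_j+a_{ij}N^{1/3}\rfloor .
\]
Write $\mathcal D_N$ and $\mathcal T_N$ for the corresponding functions. Poisson last passage percolation converges to the directed landscape uniformly on compact sets \cite[Theorem 1.7 and the remarks following it]{DV}. This gives
\begin{equation}\label{eq:DV}
\big(N^{-1/3}(G_{ij}-X_i-Y_j)\big)_{ij}\to S\qquad\text{in distribution.}
\end{equation}

\begin{lm}\label{lm:conv}
$\mathcal D_N\to\mathrm D$ locally uniformly in $(s,z_1,z_2)$.
\end{lm}

\begin{proof}
Parametrize the $\ell$-th circle by $w=e^{\sigma}$, with $\sigma=N^{-1/3}\zeta$, $\zeta=c_\ell+\ii u$ and $|u|\le\pi N^{1/3}$. From \eqref{eq:f},
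\[
\log f_v=(Y_j-X_i)(\cosh\sigma-1)+(X_i+Y_j)(\sinh\sigma-\sigma)-(r_v-X_i-Y_j)\sigma\ \longrightarrow\ \theta_v(\zeta).
\]
Also $\frac{\dd w'}{w'-w}\to\frac{\dd\zeta'}{\zeta'-\zeta}$, and this density is uniformly bounded for points on different circles. So the kernel converges pointwise.

For a term $f^m$ of $T_b$, put $X^m=\sum m_{ij}X_i$, $Y^m=\sum m_{ij}Y_j$ and $\sigma_0=c_\ell N^{-1/3}$. Then
\[
|f^m(w)|=f^m(e^{\sigma_0})\exp\Big(-\big(1-\cos(N^{-1/3}u)\big)\big(Y^me^{\sigma_0}-X^me^{-\sigma_0}\big)\Big),
\]
and
\[
Y^me^{\sigma_0}-X^me^{-\sigma_0}=2N^{2/3}\big(t|m|c_\ell+\kappa(m)+o(1)\big).
\]
By \eqref{eq:decay}, $|f^m(w)|\le Ce^{-cu^2}$ on the whole circle, uniformly in $N$. The entries of $\mathbf p_\ell$ are linear combinations of nonempty products of such terms. Hadamard's inequality and dominated convergence finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
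Since $\mathcal T_N^\iota=\mathcal D_N$, the functions $\mathcal T_N$ are locally bounded. Every subsequential limit is a holomorphic $\iota$-th root of $\mathrm D$ that equals $1$ at $s=0$, and there is at most one such root. So the root exists for every $a\in\R^\sP$, and $\mathcal T_N(1;\cdot)\to\tau$ uniformly on the torus. Since $\mathrm D$ is continuous in $a$, the same argument shows that $\tau$ is continuous in $a$.

Let $a$ lie in the interior of $\mathcal C$. In \eqref{eq:adm}, the numbers $n_{ij}$ with $i<k$ and $j>1$ are then positive multiples of $N^{1/3}$ up to $O(1)$. The others are positive and of order $N^{2/3}$ or $N$. So $r$ is admissible for large $N$. Each $S_{ij}$ has a continuous distribution, so Theorem \ref{thm:poisson} and \eqref{eq:DV} give \eqref{eq:main}. Both sides are continuous in $a$, which extends the identity to all of $\mathcal C$.
\end{proof}

\section{From the cone to arbitrary thresholds}\label{sec:cone}

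Let $F(b)$ denote the right-hand side of \eqref{eq:main} at $b\in\mathcal C$. Given $a\in\R^\sP$ and $R>0$, define
\[
K=\{b\in\mathcal C:\ a_v-R\le b_v\le a_v\text{ for all }v\},\qquad K^{\downarrow}=K-\R_{\ge0}^\sP,\qquad \Theta_R=\prod_v(-\partial_v)\,\1_{K^\downarrow},
\]
where the derivatives are distributional. Let $\phi_\varepsilon$ be a smooth probability density supported in $\mathcal C\cap[0,\varepsilon]^\sP$.

\begin{prop}\label{prop:cone}
The function $\Theta_R*\phi_\varepsilon$ has compact support in $\mathcal C$, and
\[
\PP(S\le a)=\lim_{R\to\infty}\lim_{\varepsilon\to0}\int(\Theta_R*\phi_\varepsilon)(b)\,F(b)\,\dd b .
\]
\end{prop}

\begin{proof}
Let $b\in K^\downarrow\setminus K$. Then some $b'\in K$ satisfies $b'\ge b$ and $b'_v>b_v$ for some $v$. The tangent cone of the polyhedron $K^\downarrow$ at $b$ therefore contains the $v$-th coordinate line, and $\partial_v\1_{K^\downarrow}$ vanishes near $b$. So $\Theta_R$ is supported in $K$. The first claim follows because $\mathcal C$ is a convex cone.

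The set $K^\downarrow$ is bounded above. Integrating in each coordinate gives
\[
(\1_{K^\downarrow}*\phi_\varepsilon)(S)=\int(\Theta_R*\phi_\varepsilon)(b)\,\1_{S\le b}\,\dd b .
\]
Take expectations and use Theorem \ref{thm:main}. As $\varepsilon\to0$, the left side tends to $\1_{K^\downarrow}(S)$, since $K^\downarrow$ is a closed down-set and $\phi_\varepsilon$ is supported in the positive orthant. Finally, $S\in\mathcal C$ almost surely, so $\PP(S\in K^\downarrow)\to\PP(S\le a)$ as $R\to\infty$.
\end{proof}

\section{The differential equations}\label{sec:pde}

In this section we prove Theorem \ref{thm:pde}. Set $s=1$ and assume $\mathrm D\ne0$. We read $\log\tau$ locally as $\iota^{-1}\log\mathrm D$. The jumps are entire and differ from $I$ by functions with Gaussian decay near their lines. The integral representation in Lemma \ref{lm:var} therefore gives an expansion $\Phi=I+\Phi^{(1)}\zeta^{-1}+\cdots$. It is uniform in the direction and may be differentiated in the parameters.

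\subsection{The function $Q$}

The branches $\Phi_{bd}$ are entire, and consecutive ones differ by the automorphism $e^{\ad T_b}$ of $\g$. For $X,X'\in\g$, the entire function $\Phi_{bd}[\Phi_{bd}^{-1}X,\Phi_{bd}^{-1}X']$ is thus independent of $b$. It tends to $[X,X']$ at infinity, as one sees by using in each vertical strip a branch adjacent to that strip. By Liouville's theorem, each $\Phi_{bd}$ is an automorphism of $\g$. Hence $\Phi^{(1)}$ is a derivation, and $\Phi^{(1)}=\ad Q$ for a unique $Q\in\g$.

\subsection{Lax equations}

Let $\nabla=\partial_{n+1,\gamma}-\zeta\,\partial_{n,\gamma}$. This operator annihilates every $f^m$, and so every $J_\ell$. Thus $(\nabla\Phi)\Phi^{-1}$ is entire, and its behavior at infinity gives
\begin{equation}\label{eq:lax1}
\nabla\Phi=-(\ad W)\,\Phi,\qquad W=\partial_{n,\gamma}Q .
\end{equation}
This is the linear system of the self-dual Yang--Mills equations \cite{Ward}. Two such operators $\nabla,\nabla'$ commute, so $\nabla W'-\nabla'W+[W,W']=0$. The terms linear in $\zeta$ cancel, and what remains is \eqref{eq:sdym}. This proves (b).

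Next, $\partial_H(f^mE_\beta)=\zeta[H,f^mE_\beta]$, and $\ad H$ commutes with the projections $\pi_n$. Hence $\partial_HJ_\ell=\zeta[\ad H,J_\ell]$, and the same Liouville argument gives
\begin{equation}\label{eq:lax2}
\partial_H\Phi=(\ad L_H)\,\Phi-\zeta\,\Phi\ad H,\qquad L_H=\zeta H+[Q,H].
\end{equation}
The compatibility of two equations \eqref{eq:lax2} reads $\partial_HL_{H'}-\partial_{H'}L_H=[L_H,L_{H'}]$. The compatibility of \eqref{eq:lax2} with \eqref{eq:lax1} reads $\nabla[Q,H]-[L_H,W]+\partial_HW=0$. The constant terms in $\zeta$ of these two identities are the equations in (c).

\subsection{The tau function}

Let $\mathsf m(\zeta)=\tr(\Phi^{-1}\Phi'\ad H)$. The matrix $J_\ell^{-1}J_\ell'$ is strictly triangular and $\ad H$ is diagonal. So the jump of $\mathsf m$ across $\Gamma_\ell$ is
\[
\mathsf m_\ell-\mathsf m_{\ell-1}=\tr\Big(\Phi_{\ell-1}^{-1}\Phi_{\ell-1}'\big(J_\ell(\ad H)J_\ell^{-1}-\ad H\big)\Big).
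\]
By \eqref{eq:var},
\[
\partial_H\log\mathrm D=-\sum_\ell\int_{\Gamma_\ell}\zeta\,(\mathsf m_\ell-\mathsf m_{\ell-1})\frac{\dd\zeta}{2\pi\ii}.
\]
The function $\mathsf m$ is the Cauchy transform of its jumps, so the right side is the coefficient of $\zeta^{-2}$ in $\mathsf m$ at infinity. This coefficient is $-\tr(\ad Q\ad H)=-\iota\,(Q,H)$, which proves the first formula in (a).

By the coefficient of $\zeta^{-1}$ in \eqref{eq:lax2},
\[
\Phi_0H=H+\zeta^{-1}[Q,H]-\zeta^{-2}\partial_HQ+\cdots .
\]
Automorphisms preserve the invariant form, so $(\Phi_0H,\Phi_0H')=(H,H')$. The coefficient of $\zeta^{-2}$ in this identity gives
\[
2\,\partial_H\partial_{H'}\log\tau=-(\partial_HQ,H')-(H,\partial_{H'}Q)=-([Q,H],[Q,H'])=\sum_{\alpha}(\alpha,H)(\alpha,H')\,q_\alpha q_{-\alpha},
\]
where the sum runs over all roots. This is the second formula in (a), and the proof of Theorem \ref{thm:pde} is complete. \qed

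\end{document}
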